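\documentclass[11pt]{article}

\usepackage[letterpaper,left=1.25in,right=1.25in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restatedmain}{Theorem~\ref{thm:main}}
\newtheorem*{restatedmatching}{Theorem~\ref{thm:matching}}

\title{Hadwiger's Conjecture Holds Half-Integrally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hadwiger's conjecture and its odd version were recently disproved, although
both are now known to hold up to a constant factor. We show that both hold
exactly, for every $t$, if a vertex may be used twice. Every graph with
chromatic number at least $t$ has $t$ disjoint, pairwise adjacent independent
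sets that can be made connected by using each vertex at most once more. In
particular, both conjectures are true for every graph in which each vertex has
a nonadjacent twin. For ordinary minors, we show that every $K_t$-minor-free
graph becomes $(2t-3)$-colorable after the deletion of a matching. This
contains the Linear Hadwiger Conjecture. The proofs are elementary and
self-contained.
\end{abstract}

\section{Introduction}

Graphs are finite and have no loops or parallel edges, and $\chi(G)$ is the
chromatic number of $G$. A vertex set is \emph{connected} if it is nonempty and
induces a connected subgraph. Two disjoint vertex sets are \emph{adjacent} if
some edge joins them. A \emph{$K_t$-model} is a family of $t$ disjoint,
pairwise adjacent connected sets, called \emph{branch sets}. A graph with no
$K_t$-model is \emph{$K_t$-minor-free}.

The following conjecture dates from 1943.

\begin{conjecture}[Hadwiger~\cite{hadwiger}]\label{conj:hadwiger}
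For every integer $t\geq1$, every graph $G$ with $\chi(G)\geq t$ has a
$K_t$-model.
\end{conjecture}

It is true for $t\leq6$; see~\cite{rst}. Gerards and Seymour
(see~\cite{jensen-toft}) conjectured that $G$ even has an \emph{odd $K_t$
minor}. This consists of $t$ disjoint trees, each properly colored red and
blue, such that every two of the trees are joined by a monochromatic edge.

For $K_t$-minor-free graphs, the bound $\chi(G)=O(t\sqrt{\log t})$ of
Kostochka~\cite{kostochka} and Thomason~\cite{thomason} stood until the work of
Norin, Postle and Song~\cite{nps}. Delcourt and Postle~\cite{dp} reached
$O(t\log\log t)$, and Lin~\cite{lin} and Liu and Luo~\cite{liu-luo} went
further. Norin and Steiner then proved the Linear Hadwiger Conjecture, that is,
the bound $O(t)$; see~\cite[Section~1.1]{pw} for this history. The smallest
constant in the literature known to us is the following.

\begin{theorem}[Postle--Wood~\cite{pw}]\label{thm:pw}
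Every $K_t$-minor-free graph is $30(t-1)$-colorable.
\end{theorem}

The exact conjectures, however, are false. K\"uhn, Sauermann, Steiner and
Wigderson~\cite{kssw} disproved the odd version, and OpenAI~\cite{openai}
disproved Conjecture~\ref{conj:hadwiger}. Ryan showed that the constant $30$
cannot be replaced by any constant below $3/2$; see~\cite[Section~1.1]{pw}.
One may therefore ask what structure of order exactly $t$ is forced by
chromatic number $t$. We show that it is enough to let the branch sets cross.

A \emph{branch pair} in $G$ is a pair $(Y,Z)$ of disjoint vertex sets such that
$Y$ is nonempty and independent, and the edges of $G$ between $Y$ and $Z$ form
a connected graph with vertex set $Y\cup Z$. We allow $Z=\varnothing$, in which
case $|Y|=1$. We call $Y$ the \emph{core} and the vertices of $Z$ the
\emph{connectors}. A \emph{half-integral $K_t$-model} is a sequence of branch
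pairs $(Y_1,Z_1),\ldots,(Y_t,Z_t)$ such that
\begin{enumerate}
\item[(M1)] the cores $Y_1,\ldots,Y_t$ are pairwise disjoint and pairwise
adjacent, and
\item[(M2)] the sets $Z_1,\ldots,Z_t$ are pairwise disjoint.
\end{enumerate}
Thus a vertex is used at most once in a core and at most once as a connector.
If no vertex plays both roles, then coloring the cores red and the connectors
blue gives an odd $K_t$ minor. Our main result is the following.

\begin{theorem}\label{thm:main}
For every integer $t\geq1$, every graph $G$ with $\chi(G)\geq t$ has a
half-integral $K_t$-model.
\end{theorem}

Theorem~\ref{thm:main} is best possible in two respects. The order $t$ cannot
be increased, since $K_t$ does not have $t+1$ disjoint cores. And we cannot
forbid vertices to play both roles, by the counterexamples
in~\cite{kssw,openai}.

Two vertices are \emph{nonadjacent twins} if they are distinct and have the
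same neighborhood. Twins allow the two roles of a vertex to be separated, which
gives genuine minors.

\begin{corollary}\label{cor:twins}
If every vertex of a graph $G$ has a nonadjacent twin and $\chi(G)\geq t$, then
$G$ has an odd $K_t$ minor.
\end{corollary}

Adding a nonadjacent twin does not change the chromatic number. So duplicating
every vertex once destroys every counterexample to Hadwiger's conjecture, and
every counterexample to its odd version.

The closest earlier result is the theorem of Reed and
Seymour~\cite{reed-seymour} that $K_t$-minor-free graphs have fractional
chromatic number at most $2(t-1)$. Kawarabayashi and Reed~\cite{kr} treated the
odd analogue. These results relax the coloring and keep the minor integral,
whereas Theorem~\ref{thm:main} does the opposite. For instance, giving weight
$1/2$ to each set $Y_i\cup Z_i$ shows that $\chi(G)$ is at most twice the
fractional Hadwiger number studied by Fox~\cite{fox}.

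Our second result concerns ordinary minors.

\begin{theorem}\label{thm:matching}
For every integer $t\geq2$, every $K_t$-minor-free graph $G$ has a matching $M$
such that $\chi(G-M)\leq2t-3$.
\end{theorem}

Here $G-M$ is obtained by deleting the edges of $M$. Equivalently, $G$ has a
coloring with $2t-3$ colors in which every monochromatic component has at most
two vertices. Van den Heuvel and Wood~\cite{vdh-wood} obtained $2t-2$ colors
with components of order at most $\lceil(t-2)/2\rceil$. Dujmovi\'c, Esperet,
Morin and Wood~\cite{demw} obtained $t-1$ colors with components of order
bounded by a function of $t$. In Theorem~\ref{thm:matching} the order of the
components does not depend on $t$. Each color class splits into two independent
sets, so we also get $\chi(G)\leq4t-6$, which improves Theorem~\ref{thm:pw}.

We do not determine the optimal constant for proper colorings of
$K_t$-minor-free graphs. In particular, we have not been able to remove the
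matching from Theorem~\ref{thm:matching}. We prove the necessary lemmas in
Section~\ref{sec:preliminaries}, and the three results above in
Section~\ref{sec:main-proof}.

\section{Preliminaries}\label{sec:preliminaries}

We write $[m]:=\{1,\ldots,m\}$. For $X\subseteq V(G)$, the subgraph induced by
$X$ is $G[X]$, and $N_G(X)$ is the set of vertices outside $X$ that have a
neighbor in $X$. The \emph{length} of a path is its number of edges. A
\emph{block} of a connected graph on at least two vertices is a maximal
$2$-connected subgraph, or a bridge together with its ends. A graph is
bipartite if all of its blocks are.

A \emph{patch} in a graph $H$ is a pair $(P,Q)$ of disjoint independent sets
such that $P\neq\varnothing$ and $P\cup Q$ is connected. Every patch is a
branch pair. The next lemma says when a branch pair can absorb a patch.

\begin{lemma}\label{lem:absorb}
Let $(Y,Z)$ be a branch pair and $(P,Q)$ a patch in $G$, with $Y\cup Z$
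disjoint from $P\cup Q$. If $P$ meets $N_G(Y)$ and $Q$ does not, then
$(Y\cup Q,Z\cup P)$ is a branch pair.
\end{lemma}

\begin{proof}
The set $Y\cup Q$ is independent because $Y$ and $Q$ are independent and
$Q\cap N_G(Y)=\varnothing$. The edges between $Y$ and $Z$ connect $Y\cup Z$,
the edges between $Q$ and $P$ connect $P\cup Q$, and some edge joins $Y$ to
$P$. All of these edges run between $Y\cup Q$ and $Z\cup P$.
\end{proof}

Both of our theorems are proved by coloring a graph one small piece at a time,
while maintaining a model attached to each uncolored component. This framework
comes from Reed and Seymour~\cite{reed-seymour}, who built on the connected
dominating sets of Duchet and Meyniel~\cite{duchet-meyniel}. It was also used
by van den Heuvel and Wood~\cite{vdh-wood}.

Lemma~\ref{lem:parity} below finds the next piece for Theorem~\ref{thm:main}.
It is a version of the parity argument of Reed and
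Seymour~\cite{reed-seymour}. We give a full proof, since we need to know which
side of the patch meets each set.

\begin{lemma}\label{lem:parity}
Let $H$ be a connected graph, and let $N_1,\ldots,N_m$ be nonempty subsets of
$V(H)$, where $m\geq0$. Then $H$ has a patch $(P,Q)$ for which one of the
following holds.
\begin{enumerate}
\item[(a)] There are distinct $i,j\in[m]$ such that $N_i$ meets $P$ but not
$Q$, and $N_j$ meets $Q$ but not $P$.
\item[(b)] The set $P$ meets each of $N_1,\ldots,N_m$. Moreover, either
$Q=\varnothing$, or $Q\cap N_i=\varnothing$ for some $i\in[m]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that no patch satisfies (a). Let $T$ be an inclusion-minimal connected
set that meets each of $N_1,\ldots,N_m$, and put $F:=H[T]$. If $|T|=1$, then
$(T,\varnothing)$ satisfies (b). So assume that $|T|\geq2$.

Call $v\in T$ \emph{removable} if $F-v$ is connected. By the minimality of $T$,
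each removable vertex $v$ has an index $i(v)\in[m]$ with
$N_{i(v)}\cap T=\{v\}$. We first show the following.
\begin{enumerate}
\item[$(*)$] Let $R$ be an induced path of $F$ that starts at a removable
vertex $v$. If, for some $j\in[m]$, the last vertex of $R$ is its only vertex
in $N_j$, then $R$ has even length.
\end{enumerate}
Indeed, suppose that $R$ has odd length, and let $(P,Q)$ be its bipartition
with $v\in P$. The last vertex of $R$ lies in $Q$. Hence $N_j$ meets $Q$ but
not $P$, while $N_{i(v)}$ meets $P$ but not $Q$. In particular $j\neq i(v)$, so
(a) holds, a contradiction. This proves $(*)$.

Next we show that every block $B$ of $F$ is bipartite. For $x\in V(B)$, let
$F_x$ be the component of $F-E(B)$ that contains $x$. Since $B$ is a block, the
graphs $F_x$ are pairwise disjoint, they cover $T$, and every edge of $F$
between two of them belongs to $B$. Choose a vertex $v_x$ of $F_x$ at maximum
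distance from $x$ in $F_x$. Let $R_x$ be a shortest path from $v_x$ to $x$ in
$F_x$, and let $\ell(x)$ be its length.

The vertex $v_x$ is removable. If $v_x=x$, then $V(F_x)=\{x\}$, and $F-x$ is
connected because $B-x$ is. If $v_x\neq x$, then every other vertex of $F_x$
has a shortest path to $x$ avoiding $v_x$, so again $F-v_x$ is connected.

Now let $xy$ be an edge of $B$. The paths $R_x$ and $R_y$, together with $xy$,
form an induced path of $F$ from $v_x$ to $v_y$. Its only vertex in
$N_{i(v_y)}$ is $v_y$. By $(*)$, its length $\ell(x)+1+\ell(y)$ is even. Thus
the parity of $\ell$ is a proper $2$-coloring of $B$.

It follows that $F$ is bipartite. Fix a removable vertex $v$, and let $(P,Q)$
be the bipartition of $F$ with $v\in P$. Then $Q\cap N_{i(v)}=\varnothing$. For
each $j\in[m]$, a shortest path in $F$ from $v$ to $N_j\cap T$ has even length
by $(*)$, so it ends in $P$. Hence $(P,Q)$ satisfies (b).
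\end{proof}

For Theorem~\ref{thm:matching}, we keep two ordinary models at the same time,
and they are allowed to overlap each other. The following lemma finds either a
vertex that can be added to one of the models, or a path that joins them.

\begin{lemma}\label{lem:path}
Let $H$ be a connected graph, and let $\mathcal A$ and $\mathcal B$ be families
of nonempty subsets of $V(H)$. Then one of the following holds.
\begin{enumerate}
\item[(a)] Some vertex lies in every member of $\mathcal A$, or some vertex
lies in every member of $\mathcal B$.
\item[(b)] There are $A\in\mathcal A$, $B\in\mathcal B$ and an induced path
$p_1\cdots p_r$ of $H$, with $r\geq2$, whose only vertex in $A$ is $p_1$ and
whose only vertex in $B$ is $p_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails. Then every vertex lies outside some member of
$\mathcal A$ and outside some member of $\mathcal B$. Among the connected sets
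that are disjoint from at least one member of $\mathcal A\cup\mathcal B$,
choose an inclusion-maximal one, say $K$. By symmetry, we may assume that $K$
is disjoint from some $A\in\mathcal A$.

Since $A\neq\varnothing$ and $H$ is connected, there is a vertex $x\in N_H(K)$.
By the maximality of $K$, the connected set $K\cup\{x\}$ meets every member of
$\mathcal A\cup\mathcal B$. In particular, $x\in A$. Choose $B\in\mathcal B$
with $x\notin B$. Then $B$ meets $K$, and a shortest path from $x$ to $B\cap K$
in $H[K\cup\{x\}]$ satisfies (b).
\end{proof}

\section{Proof of main results}\label{sec:main-proof}

In outcome (a) of Lemma~\ref{lem:parity}, the patch can be absorbed by either
of two branch pairs. Reed and Seymour choose the one that gains more weight,
and leave the other side of the patch uncolored. Our idea is to let both pairs
absorb it. The connectors of each pair then lie in the core of the other, so
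every vertex is colored and no color is spent on connectors. This contrasts
with the star contractions of Lin~\cite{lin}, where each round of centers costs
a new color. We recall the statement.

\begin{restatedmain}
For every integer $t\geq1$, every graph $G$ with $\chi(G)\geq t$ has a
half-integral $K_t$-model.
\end{restatedmain}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $G$ has no half-integral $K_t$-model. We prove the following
statement by induction on $|C|$.
\begin{quote}
Let $C\subseteq V(G)$ be connected. Let $(Y_1,Z_1),\ldots,(Y_m,Z_m)$ be a
half-integral $K_m$-model in $G-C$, where $m\geq0$ and every core is adjacent
to $C$. Let $c_1,\ldots,c_m\in[t-1]$ be distinct. Then $G[C]$ has a proper
coloring with colors from $[t-1]$ in which, for each $i\in[m]$, no vertex of
$N_G(Y_i)$ has color $c_i$.
\end{quote}
Applying this with $m=0$ to each component of $G$ gives $\chi(G)\leq t-1$,
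which proves the theorem.

Put $N_i:=N_G(Y_i)\cap C$, and call $c_i$ the color of the $i$th pair. These
sets are nonempty, so Lemma~\ref{lem:parity} applies to $G[C]$ and gives a
patch $(P,Q)$. We color the patch and update the model as follows.

\medskip
\noindent\emph{Case 1: outcome (a) holds, with indices $i$ and $j$.}
Give color $c_i$ to $Q$ and color $c_j$ to $P$. Replace the $i$th and $j$th
pairs by
\[
  (Y_i\cup Q,\ Z_i\cup P)
  \qquad\text{and}\qquad
  (Y_j\cup P,\ Z_j\cup Q),
\]
keeping their colors. Both are branch pairs, by Lemma~\ref{lem:absorb} applied
to $(P,Q)$ and to $(Q,P)$. Each vertex of the patch has been added to one core
and to one set of connectors, and it was not used by the old model. Thus (M1)
and (M2) still hold.

\medskip
\noindent\emph{Case 2: outcome (b) holds.}
Add $(P,Q)$ to the model as a new branch pair. If $Q\neq\varnothing$, then also
choose $i$ with $Q\cap N_i=\varnothing$, give color $c_i$ to $Q$, and replace
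the $i$th pair by $(Y_i\cup Q,Z_i\cup P)$, keeping its color. This is a branch
pair by Lemma~\ref{lem:absorb}, because $P$ meets $N_i$.

Again, each vertex of the patch lies in one core and in at most one set of
connectors. The new core $P$ meets every $N_j$, so it is adjacent to every
other core. We therefore have a half-integral $K_{m+1}$-model, and so
$m+1\leq t-1$. Choose $c_{m+1}\in[t-1]\setminus\{c_1,\ldots,c_m\}$. Give this
color to $P$, and make it the color of the new pair.

\medskip
In both cases, $G[P\cup Q]$ is properly colored, and no vertex of
$(P\cup Q)\cap N_i$ has color $c_i$, for any $i\in[m]$. The pairs of the
updated model have distinct colors. Every vertex of $P\cup Q$ lies in the core
of the updated pair whose color it received.

Let $C'$ be the vertex set of a component of $G[C\setminus(P\cup Q)]$. The
updated pairs whose cores are adjacent to $C'$ form a half-integral model in
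$G-C'$. Color $G[C']$ by the induction hypothesis, applied to these pairs and
their colors. Do this for every such component.

Consider an edge $uv$ with $u\in C'$ and $v\in P\cup Q$. The core containing
$v$ is adjacent to $C'$, so its pair was retained for $C'$, and $u$ avoids its
color. This is the color of $v$. Hence the coloring of $G[C]$ is proper.
Finally, if $u\in C'\cap N_i$ for some $i\in[m]$, then $u$ has a neighbor in
the updated $i$th core, which contains $Y_i$. So $u$ does not have color $c_i$.
This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twins}]
Partition $V(G)$ into classes of vertices with equal neighborhoods. Each class
is independent and has at least two vertices. Choose distinct vertices $v$ and
$v'$ in each class, and let $H$ be the subgraph induced by the chosen vertices
$v$. A coloring of $H$ extends to $G$ by coloring each class alike, so
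$\chi(H)=\chi(G)\geq t$.

By Theorem~\ref{thm:main}, $H$ has a half-integral $K_t$-model
$(Y_1,Z_1),\ldots,(Y_t,Z_t)$. Put $Z_i':=\{v':v\in Z_i\}$. By (M1) and (M2),
the sets $Y_i\cup Z_i'$ are pairwise disjoint. Since $v$ and $v'$ have the same
neighbors, each $Y_i\cup Z_i'$ is spanned by a tree all of whose edges run
between $Y_i$ and $Z_i'$. Color every $Y_i$ red and every $Z_i'$ blue. By (M1),
every two of these trees are joined by an edge with two red ends. They
therefore form an odd $K_t$ minor.
\end{proof}

To work with ordinary minors, we divide the colors between two models and only
let a piece be shared by branch sets from different models. Each model then
remains disjoint. The price is that we can no longer control the parity of the
shared path, and a path of even length receives one monochromatic edge. We
recall the statement.

\begin{restatedmatching}
For every integer $t\geq2$, every $K_t$-minor-free graph $G$ has a matching $M$
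such that $\chi(G-M)\leq2t-3$.
\end{restatedmatching}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Call a coloring \emph{good} if its colors lie in $[2t-3]$ and its monochromatic
edges form a matching. We prove the following statement by induction on $|C|$.
\begin{quote}
Let $C\subseteq V(G)$ be connected. Let $A_1,\ldots,A_p$ be a $K_p$-model and
$B_1,\ldots,B_q$ a $K_q$-model in $G-C$, where $p,q\geq0$ and all $p+q$ branch
sets are adjacent to $C$. Let $a_1,\ldots,a_p,b_1,\ldots,b_q\in[2t-3]$ be
distinct. Then $G[C]$ has a good coloring in which no vertex of $N_G(A_i)$ has
color $a_i$, for $i\in[p]$, and no vertex of $N_G(B_j)$ has color $b_j$, for
$j\in[q]$.
\end{quote}
The two models may intersect each other. The theorem follows by applying the
statement with $p=q=0$ to each component of $G$.

We call $a_i$ and $b_j$ the colors of $A_i$ and $B_j$. Adding $C$ to either
model gives a larger model, so $p,q\leq t-2$. Apply Lemma~\ref{lem:path} to
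$G[C]$, with
\[
  \mathcal A:=\{N_G(A_i)\cap C:i\in[p]\}
  \qquad\text{and}\qquad
  \mathcal B:=\{N_G(B_j)\cap C:j\in[q]\}.
\]
We choose a nonempty set $S\subseteq C$, color it, and update the models.

\medskip
\noindent\emph{Case 1: outcome (a) holds.}
By symmetry, assume that some $v\in C$ has a neighbor in every $A_i$. Put
$S:=\{v\}$. Since $p+q\leq2t-4$, some color of $[2t-3]$ is used by neither
model. Give this color to $v$, and add $\{v\}$ to the first model as a new
branch set with this color. Leave the second model unchanged.

\medskip
\noindent\emph{Case 2: outcome (b) holds.}
Let $v_1\cdots v_r$ be an induced path in $G[C]$, with $r\geq2$, whose only
vertex in $N_G(A_i)$ is $v_1$ and whose only vertex in $N_G(B_j)$ is $v_r$. Let
$S$ be its vertex set. Color $v_1,\ldots,v_{r-1}$ alternately with $b_j$ and
$a_i$, starting with $b_j$, and color $v_r$ with $a_i$. Only the edge
$v_{r-1}v_r$ can be monochromatic. Neither $v_1$ has color $a_i$ nor $v_r$ has
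color $b_j$. Replace $A_i$ by $A_i\cup S$ and $B_j$ by $B_j\cup S$, keeping
their colors. Both sets are connected, and only one branch set in each model
has grown, so both families are still models.

\medskip
In both cases, the coloring of $G[S]$ is good and obeys the required
restrictions. The updated branch sets have distinct colors, and every vertex of
$S$ lies in the updated branch set whose color it received.

For each component $G[C']$ of $G[C\setminus S]$, keep in each updated model
only the branch sets adjacent to $C'$, and color $G[C']$ by the induction
hypothesis. If $u\in C'$ has a neighbor $v\in S$, then the branch set with the
color of $v$ is adjacent to $u$, so $u$ avoids that color. Thus no edge between
$S$ and $C\setminus S$ is monochromatic, and the resulting coloring of $G[C]$
is good. Each original branch set is contained in the updated branch set of the
same color, so the required restrictions also hold on $C\setminus S$. This
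completes the induction.
\end{proof}

\medskip
\noindent\textbf{Statement of AI Use.}
The results, proofs and text of this manuscript were produced by an AI system.

\end{document}
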